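# The Gaussian phase transition holds for partial Fourier sensing and for matrix completion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the sharp threshold for exact recovery in two classical problems with structured measurements. The first is ℓ₁ minimization from randomly chosen rows of a Fourier matrix, a Hadamard matrix, or any orthogonal matrix with entries of size O(m^{-1/2}). For signals with random support and signs, the threshold is the Donoho–Tanner curve, as Donoho and Tanner observed numerically in 2009. The second is nuclear norm completion of a matrix with random singular vectors and rank proportional to its dimension. In both problems the threshold is the normalized squared Gaussian width of the descent cone, although the measurements are not Gaussian.

## 1. Results

We consider two models. In both, the signal is independent of the sample, δ ∈ (0,1) is fixed, m → ∞, and the signal has *density* p → ρ ∈ (0,1).

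**Model S (sparse vectors).** Let O be a deterministic m×m orthogonal matrix with |O_{ik}| ≤ μ/√m, where μ is fixed. Partition its rows into blocks of size one or two, and observe each block independently with probability δ. The signal x ∈ ℝ^m has i.i.d. signs, equal to ±1 with probability p/2 each and to 0 otherwise. Its nonzero magnitudes are arbitrary. We minimize the ℓ₁ norm subject to the observed coordinates of Ox. Put

$$\theta=\rho,\qquad d\nu(u)=(1-\rho)\sqrt{2/\pi}\,e^{-u^2/2}\,du\quad(u\ge0).$$

This model includes Hadamard and discrete cosine matrices. It also includes the discrete Fourier transform, where a block consists of the cosine and sine at one frequency.

**Model M (matrix completion).** Let m ≤ n with m/n → β ∈ (0,1], and let r = pm. The signal is x = UΣVᵀ ∈ ℝ^{m×n}, where U and V are independent uniformly random orthonormal r-frames and Σ is any positive diagonal matrix. This is the random orthogonal model of Candès and Recht [CR]. Each entry is observed independently with probability δ. We minimize the nuclear norm subject to the observed entries. Put u_± = √(1−βρ) ± √(β(1−ρ)) and

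$$\theta=1-(1-\rho)(1-\beta\rho),\qquad d\nu(u)=\frac{\sqrt{(u_+^2-u^2)(u^2-u_-^2)}}{\pi\beta u}\,du\quad(u_-\le u\le u_+).$$

In both models define

$$\delta_*(\rho)=\min_{\lambda\ge0}\Big\{\theta+\rho\lambda^2+\int(u-\lambda)_+^2\,d\nu(u)\Big\}.$$

We write w.h.p. for "with probability tending to one".

**Theorem 1.** *In each of Models S and M:*

1. *If δ > δ\_\*(ρ), then w.h.p. x is the unique minimizer.*
2. *If δ < δ\_\*(ρ), then w.h.p. x is not a minimizer.*

Recovery is monotone in the sample and in the support, and δ\_\* is continuous. So the theorem also holds for uniformly random samples and supports of prescribed size.

Some hypothesis on the support is necessary. For the Walsh–Hadamard matrix and a support that is a subgroup of bounded index, w.h.p. the kernel contains a nonzero vector on that support. We do not treat ρ → 0 or the width of the transition.

### Previous results

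**Gaussian and independent measurements.** The number δ\_\* is the known threshold for Gaussian measurements. For ℓ₁ minimization this is due to Donoho and Tanner [D, DT1]. Stojnic [S], Oymak and Hassibi [OH], and Chandrasekaran, Recht, Parrilo and Willsky [CRPW] developed the Gaussian width approach. Amelunxen, Lotz, McCoy and Tropp [ALMT] proved it sharp for general convex programs; see also [DGM]. Bayati, Lelarge and Montanari [BLM] and Oymak and Tropp [OT] proved universality for measurement matrices with independent entries. Neither of our models is of this kind.

**Partial Fourier and Hadamard matrices.** Donoho and Tanner [DT2] observed the Gaussian curve numerically for these ensembles and posed the universality problem. The classical guarantee needs order k log m measurements at sparsity k [CRT]. Recently Chen, Zhang, Ji, Dong and Liu [CZJDL] proved exact recovery on random supports, for all signs at once, when ρ is below a constant depending on δ and μ. Their result does not locate the transition.

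Dudeja, Sen and Lu [DSL] and Wang, Zhong and Fan [WZF] proved universality of iterative algorithms for such matrices, and [DSL] also treats strongly convex regularized least squares. These results control averaged errors and do not give exact recovery by ℓ₁ minimization.

**Matrix completion.** The line of work [CR, CT, G] recently reached the bound O(μ₀rn log n) on the number of entries, where μ₀ is the incoherence [H, MC]. This exceeds mn when r is proportional to n. I know of no earlier determination of the threshold in that regime.

What is new in Theorem 1 is the exact threshold for exact recovery, with both directions, in both models.

### Method

The key idea of [CRPW] is to compute the width of the descent cone on the dual side, as the distance from a Gaussian vector to the cone over the subdifferential. The nearest point of a dilated subdifferential is found by clipping. Gordon's theorem then converts width into recovery, but it is unavailable for our measurements.

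We instead iterate the clipping map. The width calculation turns out to be exactly the condition under which the iteration can be made to contract (§2). This gives an approximate dual certificate above δ\_\* and a descent direction below it (§§3–5).

The main obstacle is to make the certificate exact, since restricted isometry fails at these densities. We overcome it by starting from a slightly larger signal and thinning it at random. Thinning turns any fixed residual into centered noise, and repeated thinning removes the residual at a doubly exponential rate (§6).

Several ideas are borrowed. The iteration has the form of orthogonal or vector approximate message passing [MP, RSF], and [BLM] used message passing to build certificates. Correcting with fresh samples is Gross's golfing scheme [G], and Lemma 6 combines it with truncation as in [LV]. The freeness of graph matrices and the concatenation rule in §5.1 parallel the work of Potechin and Xu [PX] on the Lovász theta function. We prove the version we need.

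## 2. The Gaussian calculation

### Notation

In Model S, let 𝓗 = ℝ^m and n = m. Put ⟨X,Y⟩ = m⁻¹∑X_kY_k, and let ‖·‖ be the maximum norm. A *standard Gaussian* G has i.i.d. N(0,1) entries.

In Model M, let 𝓗 = ℝ^{m×n}. Put ⟨X,Y⟩ = m⁻¹Tr(XYᵀ), and let ‖·‖ be the operator norm. A standard Gaussian has i.i.d. N(0,1/n) entries.

Write |X|² = ⟨X,X⟩. Then |X| ≤ ‖X‖ and 𝔼|G|² = 1. Let f be the norm dual to ‖·‖. It is our objective divided by m.

The *pattern* of x is E = sign(x) or E = UVᵀ. Let T^⊥ be the space of vectors vanishing on the support of x, or the space {PXQ : X ∈ 𝓗}, where P = I−UUᵀ and Q = I−VVᵀ. Let T be its orthogonal complement, and let P_T and P_⊥ be the two projections. With 𝔹 = {Z ∈ T^⊥ : ‖Z‖ ≤ 1}, we have ∂f(x) = E+𝔹. The directional derivative

$$f'(x;Y)=\langle E,Y\rangle+f(P_\perp Y)$$

is the support function of E+𝔹, and is 1-Lipschitz for |·|.

Let L_d be the span of the measurement vectors observed at sampling rate d. Then L_d^⊥ has the law of L_{1−d}. A sum of independent copies L_{d₁}+L_{d₂}+⋯ can be coupled to lie inside L_{d₁+d₂+⋯}.

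The signal x is the unique minimizer if

$$L_\delta+T^\perp=\mathcal H\quad\text{and}\quad E+Z\in L_\delta\ \text{ for some } Z\in T^\perp \text{ with } \|Z\|<1. \tag{1}$$

Indeed, for nonzero Y ∈ L_δ^⊥ we then have P_⊥Y ≠ 0 and f′(x;Y) ≥ (1−‖Z‖)f(P_⊥Y) > 0.

Finally, Γ denotes independent noise: a uniform sign vector in Model S, and a standard Gaussian in Model M.

### The clipping map

Fix b ∈ (0,1] and κ ≥ 0, with κ = 0 in Model S. Put

$$E_\kappa=E+\kappa P_T\Gamma,\qquad K=E_\kappa+b\mathbb B .$$

The Euclidean projection onto λK is

$$\Pi(X)=\lambda E_\kappa+\operatorname{clip}(P_\perp X).$$

Here clip truncates absolute values of coordinates, or singular values, at bλ. It is itself a projection onto a convex set, so it is 1-Lipschitz for |·|.

By the law of large numbers and the Marchenko–Pastur law, the following limits hold in probability and in mean:

$$\langle G,\Pi(G)\rangle\to\int u\min(u,b\lambda)\,d\nu,\qquad |\Pi(G)|^2\to(\rho+\kappa^2\theta)\lambda^2+\int\min(u,b\lambda)^2d\nu,$$

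$$|G-\Pi(G)|^2\to D(\lambda):=\theta+(\rho+\kappa^2\theta)\lambda^2+\int(u-b\lambda)_+^2\,d\nu .$$

The function D is strictly convex, with D(0) = 1 and D′(0) < 0. So it has a minimizer λ\_\* > 0, with minimum D\_\* ∈ (0,1). The value D\_\* is continuous in (ρ,b,κ), and equals δ\_\*(ρ) when b = 1 and κ = 0.

For d ∈ (0,1) we consider two cases:

- **(a)** d > D\_\* and Φ = Π;
- **(b)** 1−d < D\_\* and Φ = id − Π.

Let χ = lim⟨G,Φ(G)⟩ and q = lim|Φ(G)|². Put

$$\sigma=\sqrt{(1-d)/d},\qquad F=\frac\sigma\chi\,(\Phi-\chi\,\mathrm{id}).$$

**Lemma 2.** *In either case we can choose λ > 0 so that 0 < χ < q, ⟨G,F(G)⟩ → 0 and |F(G)| → 1. Moreover, there is h < 1 with the following property. If G and G′ are jointly Gaussian and standard, with entrywise correlation c, and are independent of (E,Γ), then*

$$\limsup \mathbb E|F(G)-F(G')|^2\le h\,\mathbb E|G-G'|^2. \tag{2}$$

*Proof.* In both cases the limits above give 0 < χ ≤ 1 and q−χ = λD′(λ)/2. At λ = λ\_\*, therefore, χ = q. The common value is 1−D\_\* in case (a) and D\_\* in case (b), so χ²/q > 1−d there. As λ → ∞, χ²/q → 0. Choose λ > λ\_\* with

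$$\chi^2=(1-d)q.$$

Then q > χ, and hence χ > 1−d. Also ⟨G,F(G)⟩ → 0 and |F(G)|² → σ²(q/χ²−1) = 1.

The Jacobian J of Φ is almost everywhere symmetric with 0 ⪯ J ⪯ I, because Π is a projection onto a convex set. Let tr denote the trace divided by dim 𝓗. Gaussian integration by parts gives 𝔼 tr J → χ. Since J² ⪯ J,

$$\limsup\mathbb E\operatorname{tr}\big((\nabla F)^2\big)\le\sigma^2(1/\chi-1)=:h<1 .$$

Condition on (E,Γ) and expand F = ∑F_k by Hermite degree. Since 1−c^k ≤ k(1−c),

$$\mathbb E|F(G)-F(G')|^2=2\sum_k(1-c^k)\,\mathbb E|F_k|^2\le2(1-c)\,\mathbb E\operatorname{tr}\big((\nabla F)^2\big).$$

As 𝔼|G−G′|² = 2(1−c), this proves (2). ∎

Let P_L be the projection onto L_d, and put 𝒲 = (P_L − dI)/√(d(1−d)). Then I+σ𝒲 = P_L/d. So the iteration Z_{t+1} = 𝒲F(Z_t) satisfies

$$Y_t:=\frac\chi\sigma\big(F(Z_t)+\sigma Z_{t+1}\big)=\Phi(Z_t)+\chi(Z_{t+1}-Z_t)\in L_d. \tag{3}$$

If the iterates behave like Gaussians, (2) forces Z_{t+1}−Z_t to become small.

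## 3. Approximate solutions, and failure below the threshold

The next two propositions are proved in §4 for Model S and in §5 for Model M.

**Proposition 3.** *In case (a) or (b), with λ from Lemma 2, there is a constant C with the following property. For every small ζ > 0, w.h.p. there are Z ∈ 𝓗 and Y ∈ L_d with*

$$|Y-\Phi(Z)|\le C\zeta,\qquad \big|\langle Z-\Phi(Z),\Phi(Z)\rangle-(\chi-q)\big|\le C\zeta .$$

**Proposition 4.** *If δ > D\_\*, then the distance from K to L_δ in the norm ‖·‖ tends to zero in probability.*

**Proof of Theorem 1(2).** Take b = 1, κ = 0 and d = 1−δ. Apply case (b) of Proposition 3 to L_δ^⊥. The point Π(Z) maximizes ⟨·, Z−Π(Z)⟩ over λK = λ∂f(x). Therefore

$$\lambda f'(x;\Phi(Z))=\langle Z-\Phi(Z),\Phi(Z)\rangle\le\chi-q+C\zeta .$$

Since χ < q, for small ζ we get f′(x;Y) < 0 with Y ∈ L_δ^⊥. Thus x is not a minimizer. ∎

## 4. Propositions 3 and 4 in Model S

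We use the following special case of [DSL, Theorem 2], in which (z⁰,v) is the auxiliary information. See also [WZF, Theorem 2.8].

**Theorem 5 (Dudeja–Sen–Lu).** *Let Ψ be deterministic symmetric m×m matrices of bounded operator norm. Assume that the largest entries of Ψ and Ψ²−I are O(m^{−1/2+ε}) for every ε > 0. Let S be a diagonal matrix of uniform signs, let v have i.i.d. Bernoulli(ρ) entries, and let z⁰ ∼ N(0,I), all independent.*

*Let φ(z,v) be Lipschitz in z, with 𝔼[gφ(g,v₁)] = 0 and 𝔼[φ(g,v₁)²] = 1 for an independent standard normal g. Define z^{t+1} = SΨS φ(z^t,v), with φ applied coordinatewise.*

*Then for fixed t, the empirical law of (z^t_k, z^{t+1}_k, v_k) converges in probability, in the Wasserstein-2 metric, to the law of (g_t, g′_t, v₁). Here (g_t, g′_t) is a Gaussian pair of standard normals with correlation c_t, independent of v₁, and*

$$c_0=0,\qquad c_{t+1}=\mathbb E[\varphi(g_t,v_1)\varphi(g'_t,v_1)].$$

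**Proof of Proposition 3.** Take Ψ = 𝒲. Each entry of 𝒲 is a sum of at most m independent centered terms of size O(1/m). By Hoeffding's inequality and the Borel–Cantelli lemma, almost surely all entries are O(√(log m/m)). Also

$$\mathcal W^2=I+\frac{1-2d}{\sqrt{d(1-d)}}\,\mathcal W .$$

So Theorem 5 applies conditionally on the sample.

Write E = Sv. We may assume p = ρ, since changing o(m) entries of v changes each iterate by o(1) in |·|. Because clip is odd, F(X) = Sφ(SX,v) for a function φ that is Lipschitz in its first argument. By Lemma 2, φ has the required normalization.

Start the iteration (3) from a standard Gaussian Z₀, and put z^t = SZ_t. By (2), 1−c_{t+1} ≤ h(1−c_t). Hence, in probability,

$$|Z_{t+1}-Z_t|^2\to2(1-c_t)\le2h^t,\qquad \langle Z_t-\Phi(Z_t),\Phi(Z_t)\rangle\to\chi-q .$$

Take Z = Z_t and Y = Y_t with t large. ∎

**Lemma 6.** *For fixed R ∈ ℝ^m and ε ∈ (0,1),*

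$$\mathbb E\min_{Y\in L_\varepsilon}\|R-Y\|\le256\,\mu^2\varepsilon^{-2}|R| .$$

*Proof.* Take independent samples at rates ε_j = 2^{−j}ε for j ≥ 1, with projections P_j. Put R₁ = R. Given R_j, let X_j = R_j − ε_j⁻¹P_jR_j.

Each coordinate of X_j has the form ∑_B w_B y_B, summed over blocks. The w_B are independent and centered with |w_B| ≤ ε_j⁻¹. By Cauchy–Schwarz within each block, ∑y_B² ≤ 2μ²|R_j|². So the conditional fourth moment of each coordinate is at most 12μ⁴ε_j⁻⁴|R_j|⁴.

Truncate X_j at level t_j = 32μ²ε_j⁻²|R_j|, and let R_{j+1} be the remainder. Since (|u|−t)₊² ≤ u⁴/t², we have 𝔼[|R_{j+1}|² | R_j] ≤ |R_j|²/64. Thus 𝔼|R_j| ≤ 8^{1−j}|R|, and R_j → 0 almost surely.

Modulo L_ε, the vector R is therefore the sum of the truncated parts. This sum has norm at most ∑t_j, and ∑𝔼t_j ≤ 256μ²ε⁻²|R|. ∎

**Proof of Proposition 4.** Choose d ∈ (D\_\*,δ). Take Y and Z from case (a) of Proposition 3. Apply Lemma 6 to R = Y−Π(Z), using a fresh sample at rate δ−d. Since Π(Z) ∈ λK and ζ is arbitrary, Markov's inequality finishes the proof. ∎

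## 5. Propositions 3 and 4 in Model M

Here 𝒲X = W∘X is an entrywise product, where W has i.i.d. bounded entries of mean 0 and variance 1. We prove directly that the iterates behave like Gaussians.

### 5.1 Moments

Take disjoint index sets I₁, I₂, I₃ of sizes m, n, r, called the three *types*. Put β_i = lim|I_i|/n > 0. Take independent matrices with i.i.d. N(0,1/n) entries: G₀ and Γ on I₁×I₂, A on I₁×I₃, and B on I₂×I₃. We realize the singular vectors as

$$U=A(A^{\mathsf T}A)^{-1/2},\qquad V=B(B^{\mathsf T}B)^{-1/2}.$$

A *shape* α consists of:

- a path v₀,…,v_ℓ, with ℓ ≥ 1, whose vertices have types;
- a label G₀, Γ, A or B on each edge, consistent with the types of its ends in either order;
- a set of *chords*, each joining a vertex of type 1 to a vertex of type 2. A chord may be parallel to an edge.

The matrix M_α is defined as follows. Its (x,y) entry is a sum over the injective, type-preserving maps from the vertices to indices with v₀ ↦ x and v_ℓ ↦ y. The summand is the product of the Gaussian entries on the edges and the entries of W on the chords.

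Reversing the path gives a shape αᵀ, with matrix M_αᵀ. Let ω_α be the product of the numbers β_i over the interior vertices. Let c_α be the same product with v_ℓ included.

A shape is *prime* if it is a single edge without a chord, or if it contains the *outer chord* {v₀,v_ℓ}. A *string* is a concatenation of primes. Its decomposition into primes is unique. The empty string of each type represents the identity matrix.

Let 𝒫 be the family of matrices generated from all M_α and the identities by transposition, products, linear combinations with constant coefficients, and X ↦ W∘X, whenever the types permit. Every expression is fixed as n → ∞.

**Lemma 7.** *If X ∈ 𝒫 is indexed by I_i×I_i, there is a number τ(X) such that 𝔼X_{xx} → τ(X) and max_x|X_{xx}−τ(X)| → 0 in probability.*

*Proof.* The entry X_{xx} is a linear combination of sums over closed walks from x, in which certain positions may be required to carry distinct indices. The weight of a walk is the product of its Gaussian steps and of entries of W at certain pairs of its vertices. Group the walks by the coincidences among their indices.

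A nonzero expectation requires an even number 2ℓ of steps, with each edge traversed at least twice. Such a walk has expected weight O(n^{−ℓ}) and visits at most ℓ indices other than x. Up to an error O(1/n), only the walks that traverse each edge of an ℓ-edge tree exactly twice contribute. Hence 𝔼X_{xx} = τ_n+O(1/n), where τ_n is a fixed polynomial in m/n and r/n.

Apply the same count to X_{xx}², which involves two closed walks from x. A closed walk on a tree uses every edge an even number of times. In a leading term the two walks therefore share no edge, and so they share no vertex except x. Their weights are then independent. This gives 𝔼X_{xx}² = τ_n²+O(1/n), so Var X_{xx} = O(1/n).

By hypercontractivity, the L⁴ and L² norms are comparable for polynomials of bounded degree in independent Gaussian and Bernoulli(d) variables. So the fourth central moment of X_{xx} is O(n⁻²). A union bound over x finishes the proof. ∎

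Call N ∈ 𝒫 *null* if τ(NNᵀ) = 0, and write X ≡ X′ if X−X′ is null. The functional τ is a limit of normalized expected traces. By Cauchy–Schwarz and cyclicity, nullity is preserved by sums, by transposition, and by multiplication by elements of 𝒫. It is also preserved by N ↦ W∘N, because W is bounded. For matrices on I₁×I₂, write ⟨X,X′⟩_τ = τ(XX′ᵀ), with seminorm |·|_τ.

**Lemma 8.** *Let s₁,…,s_k be strings whose matrix product is indexed by I_i×I_i, and list all their primes in order. Then*

$$\tau(M_{s_1}\cdots M_{s_k})=\sum\ \prod_{\text{pairs}}c_\alpha .$$

*The sum is over the noncrossing pairings in which each pair consists of a prime α and a later occurrence of αᵀ, and no pair lies within one string.*

*Proof.* Consider a leading walk with nonzero expected weight. It traverses each edge of a tree exactly twice. Each occurrence of a prime traces a simple path in this tree.

Take an occurrence α with an outer chord. Since W is centered, the corresponding entry of W must appear again. By injectivity it appears in another occurrence α′. The path of α′ contains both ends of the path of α, so it contains the whole path.

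The prime α′ has a chord, so it has an outer chord. By the same argument its path lies in the path of an occurrence α″ ≠ α′. No edge is used three times, so α″ = α.

Thus α and α′ trace the same path in opposite directions, and no other occurrence uses its edges. Every edge label and every chord of either one must then be repeated in the other. So α′ = αᵀ. The chordless primes are paired among themselves. The pairing is noncrossing because the walk is the contour of a tree.

Conversely, a noncrossing pairing of this form determines such a walk, in which every variable that occurs does so exactly twice. The walk is injective along each string exactly when no pair lies within a string. Each pair introduces the vertices of α other than v₀, and so contributes the factor c_α. ∎

When every string is a single prime, Lemma 8 is the usual Wick formula for Gaussian matrices. This gives the following rule.

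> **Gaussian substitution.** The value of τ on a polynomial in primes is unchanged if the M_α are replaced by independent Gaussian matrices with entry variance ω_α/n, one for each pair {α,αᵀ}.

Let 𝒢 be the span of the matrices M_α on I₁×I₂ for which α is a prime with an outer chord. Under substitution, the elements of 𝒢+ℝG₀ become jointly Gaussian matrices with entrywise covariance ⟨·,·⟩_τ/n. They are independent of A, B and Γ.

**Lemma 9.** *Let X and X′ be polynomials in primes, indexed by I₁×I₂ and τ-orthogonal to 𝒢. Then W∘X is equivalent under ≡ to an element of 𝒢, and ⟨W∘X, W∘X′⟩_τ = ⟨X,X′⟩_τ.*

*Proof.* For a prime α and a string s = α₁s′ with first prime α₁, we claim that

$$M_\alpha M_s\equiv M_{\alpha s}+\mathbf 1_{\{\alpha_1=\alpha^{\mathsf T}\}}\,c_\alpha M_{s'} . \tag{4}$$

Multiply on the right by any product of strings and apply Lemma 8. The pairings in which α is not matched into s are those counted by M_{αs}. If α is matched into s, its partner must be α₁, since otherwise the primes in between would be paired within s. These pairings give the second term. Taking the right factor to be the transpose of the difference of the two sides proves (4).

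By induction, X ≡ ∑a_sM_s, a finite sum over strings. Lemma 8 gives ⟨M_s,M_{s′}⟩_τ = ω_s𝟏_{s=s′}. Since X is orthogonal to 𝒢, no string in this sum has an outer chord.

Let [s] be the prime obtained by adding the outer chord to s. Then W∘M_s = M_{[s]}, the map s ↦ [s] is injective, and ω_{[s]} = ω_s. Both assertions follow. ∎

### 5.2 A polynomial iteration

Fix a small ζ > 0. Below, C and the constants in O(ζ) do not depend on ζ.

W.h.p. the spectra of AᵀA and BᵀB lie in a fixed compact subset of (0,∞), and a standard Gaussian has norm at most 2.1. Approximating u^{−1/2} uniformly gives polynomials Û in A, Aᵀ and V̂ in B, Bᵀ with ‖Û−U‖, ‖V̂−V‖ ≤ ζ w.h.p. Put

$$\hat P=I-\hat U\hat U^{\mathsf T},\qquad \hat Q=I-\hat V\hat V^{\mathsf T},\qquad \hat E=\hat U\hat V^{\mathsf T}+\kappa(\Gamma-\hat P\Gamma\hat Q).$$

Choose an odd polynomial ψ within ζ of min(u,bλ) on [0,4]. Applied to singular values, it defines a polynomial in a matrix and its transpose. Put

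$$\Pi^\sharp(Z)=\lambda\hat E+\hat P\operatorname{clip}(\hat PZ\hat Q)\hat Q,\qquad \hat\Pi(Z)=\lambda\hat E+\hat P\,\psi(\hat PZ\hat Q)\,\hat Q .$$

W.h.p., for all Z simultaneously,

$$\operatorname{dist}_{\|\cdot\|}(\Pi^\sharp(Z),\lambda K)\le C\zeta,\qquad|\Pi^\sharp(Z)-\Pi(Z)|\le C\zeta(1+|Z|). \tag{5}$$

For a standard Gaussian G, w.h.p. ‖P̂GQ̂‖ ≤ 2.5, and so |Π̂(G)−Π(G)| ≤ Cζ.

Let Φ̂ be Π̂ in case (a) and id−Π̂ in case (b). Define F̂ = ĉ(Φ̂ − χ̂ id), choosing the constants χ̂ and ĉ > 0 so that ⟨G,F̂(G)⟩ → 0 and |F̂(G)| → 1. By Lemma 2, χ̂ = χ+O(ζ) and ĉ = σ/χ+O(ζ). Thus |F̂(G)−F(G)| ≤ Cζ w.h.p. Now set

$$Z_0=G_0,\qquad Z_{t+1}=W\circ\hat F(Z_t).$$

We claim that for t ≥ 1, Z_t is equivalent to an element of 𝒢 of τ-norm one. Suppose that t = 0, or that the claim holds for t. Under Gaussian substitution, any element of 𝒢 is a multiple of Z_t plus a Gaussian matrix independent of (Z_t,A,B,Γ). Both terms are orthogonal to F̂(Z_t) in the limit. Lemma 9 then gives the claim for t+1.

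Put e_t = |Z_{t+1}−Z_t|_τ. By Lemma 9, Gaussian substitution and (2),

$$e_{t+1}=|\hat F(Z_{t+1})-\hat F(Z_t)|_\tau\le\sqrt h\,e_t+C\zeta .$$

So we can fix t = t(ζ) with e_t ≤ Cζ. As in (3), put

$$Z=Z_t,\qquad Y=\frac\chi\sigma\big(\hat F(Z_t)+\sigma Z_{t+1}\big)\in L_d .$$

Then |Y−Φ̂(Z)|_τ ≤ Cζ.

Let ‖X‖_rc be the largest Euclidean length of a row or column of X, so that |X| ≤ ‖X‖_rc. Applying Lemma 7 to XXᵀ and XᵀX, with X = Y−Φ̂(Z), gives

$$\|Y-\hat\Phi(Z)\|_{rc}\le C\zeta\quad\text{w.h.p.} \tag{6}$$

We must allow for outlying singular values of X = P̂ZQ̂. For all sufficiently large fixed k,

$$(\psi(u)-\min(u,b\lambda))^2\le\zeta^2+(u/3)^{2k}\qquad(u\ge0).$$

So Δ = ψ(X)−clip(X) satisfies ΔΔᵀ ⪯ ζ²I+(XXᵀ/9)^k. W.h.p. the squared length of every row x of P̂ΔQ̂ is therefore at most

$$C\zeta^2+C\big(\hat P(XX^{\mathsf T}/9)^k\hat P\big)_{xx}.$$

By Lemma 7 and Gaussian substitution, the last diagonal entry converges, uniformly in x, to a number at most C(2.5/3)^{2k}. Columns are treated in the same way. Taking k large gives

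$$\|\hat\Pi(Z)-\Pi^\sharp(Z)\|_{rc}\le C\zeta\quad\text{w.h.p.} \tag{7}$$

**Proof of Proposition 3.** Since |Z| → 1, (5) and (7) give |Φ̂(Z)−Φ(Z)| ≤ Cζ w.h.p. Together with (6), this proves the first estimate. By Gaussian substitution, ⟨Z−Φ̂(Z),Φ̂(Z)⟩ converges in probability to χ−q+O(ζ). This proves the second. ∎

**Proof of Proposition 4.** Choose d ∈ (D\_\*,δ), use case (a), and put R = Y−Π^♯(Z). By (6) and (7), ‖R‖_rc ≤ Cζ w.h.p.

We next bound the entries of R. Condition on W. Negating row x of each of G₀, Γ and A negates row x of R. Hence 𝔼[R_{xy} | W] = 0.

View R as a function of (G₀,Γ,A,B), with Frobenius norms on both sides. By the chain rule, its local Lipschitz constant is bounded by a fixed polynomial in the operator norms of G₀, Γ, A, B, Z₁,…,Z_t. For X ∈ 𝒫 and each fixed k,

$$\mathbb E\|X\|^{2k}\le\mathbb E\operatorname{Tr}(XX^{\mathsf T})^k=O(n).$$

So every fixed moment of the Lipschitz constant is at most n^{o(1)}.

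The Gaussian Poincaré inequality in L^k states that 𝔼|g−𝔼g|^k ≤ C_k𝔼‖∇g‖₂^k for a locally Lipschitz function g of independent standard normals. Our Gaussian entries have variance 1/n, so it gives 𝔼|R_{xy}|^k = O(n^{−k/3}). Taking k = 36 and a union bound, we get max|R_{xy}| ≤ n^{−1/4} w.h.p.

Let ξ be a fresh Bernoulli mask of rate ε = δ−d. The theorem of Bandeira and van Handel [BvH, Theorem 3.1] states that, for fixed R and i.i.d. standard normals g_{xy},

$$\mathbb E\|(g_{xy}R_{xy})\|\le C\big(\|R\|_{rc}+\sqrt{\log n}\,\max|R_{xy}|\big).$$

By symmetrization and contraction, w.h.p.

$$\mathbb E_\xi\|R-\varepsilon^{-1}\xi\circ R\|\le C\zeta/\varepsilon+o(1).$$

Finally,

$$\Pi^\sharp(Z)+(R-\varepsilon^{-1}\xi\circ R)=Y-\varepsilon^{-1}\xi\circ R\in L_\delta .$$

Since ζ is arbitrary, (5) and Markov's inequality finish the proof. ∎

## 6. From approximate to exact certificates

We now treat both models together, and write L = L_δ. All densities in this section are at least ρ/2.

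### 6.1 Thinning the signal

**Lemma 10.** *Let 0 < 2ε < p with εm an integer, and put c = 1−2ε/p. Given a pattern E, one can use fresh randomness to construct a pattern E′, with space T′, and a linear map 𝒜 : 𝓗 → T′^⊥ with the following properties.*

1. *If E is a random pattern of density p, then E′ is a random pattern of density p−2ε.*
2. *T^⊥ ⊂ T′^⊥ and E−E′ ∈ T′^⊥. For Z ∈ T^⊥ and s ∈ ℝ, we have ‖s(E−E′)+Z‖ ≤ max(|s|,‖Z‖).*
3. *‖𝒜R‖ ≤ ε⁻²‖R‖ for every R.*
4. *For every fixed E, every fixed R and every fixed seminorm N on 𝓗,*

$$\mathbb E\,N(R-\mathcal AR)\le C_0\varepsilon^{-2}\|R\|\;\mathbb E\,N(\Gamma),\qquad \mathbb E\,N(E'-cE)\le C_0\,\mathbb E\,N(\Gamma).$$

*The constant C₀ depends only on ρ and β.*

*Proof.* In Model S, delete each support coordinate independently with probability 2ε/p. Let 𝒜 multiply coordinates by 1 off the old support, by p/(2ε) on deleted coordinates, and by 0 on retained ones. Properties 1–3 are immediate. The vectors R−𝒜R and E′−cE have independent centered coordinates, bounded by ‖R‖/ε and by 1 respectively. Symmetrization and contraction give property 4.

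In Model M, let Θ₁ and Θ₂ be independent uniformly random projections of rank εm in ℝ^r. Let Θ₀ project onto the orthogonal complement of the sum of their ranges. It is a uniformly random projection of rank r−2εm. Put

$$E'=U\Theta_0V^{\mathsf T},\qquad \mathcal AR=\Big(P+\frac p\varepsilon U\Theta_1U^{\mathsf T}\Big)R\Big(Q+\frac p\varepsilon V\Theta_2V^{\mathsf T}\Big).$$

Properties 1–3 are again immediate. We have 𝔼E′ = cE, and independence of Θ₁ and Θ₂ gives 𝔼𝒜R = R.

Write Θ₁ and Θ₂ as conjugates of a fixed projection by independent Haar elements of SO(r). For fixed X, the function Tr(Xᵀ𝒜R) of these two rotations has Lipschitz constant at most Cε⁻²‖R‖‖X‖_F in the Frobenius metric. A centered 1-Lipschitz function on SO(r)×SO(r) has subgaussian norm O(r^{−1/2}) [Me, Theorem 5.17]. Since r is proportional to n, every linear functional ℓ satisfies

$$\|\ell(R-\mathcal AR)\|_{\psi_2}\le C\varepsilon^{-2}\|R\|\,\|\ell(\Gamma)\|_{L^2}.$$

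Talagrand's comparison theorem [V, §8.6] states that if ‖ℓ(X)‖_{ψ₂} ≤ t‖ℓ(Γ)‖_{L²} for every linear functional ℓ, then 𝔼N(X) ≤ Ct 𝔼N(Γ) for every seminorm N. This proves the first bound. The same argument applied to Θ₀ proves the second. ∎

### 6.2 Exact interpolation of noise

For M ≥ 1 define the seminorm

$$N_{T,M}(X)=\min\{\|Z\|+M\|R\|:\ Z\in T^\perp,\ X-Z-R\in L\}.$$

Let N_T be the same quantity with R = 0 required. It may be infinite, and it is a seminorm when L+T^⊥ = 𝓗. Put

$$a(T,M)=\mathbb E_\Gamma N_{T,M}(\Gamma),\qquad a(T)=\mathbb E_\Gamma N_T(\Gamma).$$

**Proposition 11.** *Suppose δ > δ\_\*(ρ), and let T come from a random pattern of density p → ρ. There is a constant a₀ such that, for every Λ ≥ 1,*

$$\liminf\mathbb P\big(L+T^\perp=\mathcal H\text{ and }a(T)\le\Lambda\big)\ge1-a_0/\Lambda .$$

*Proof.* Choose ε > 0 with ρ+2ε < 1 and δ > δ\_\*(ρ+2ε). Put J = ⌈log m⌉ and ε_j = ⌈2^{−j}εm⌉/m for 1 ≤ j ≤ J.

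Start with a random pattern of density p+2∑ε_j, which tends to ρ+2ε. Thin it successively with parameters ε₁,…,ε_J. This gives spaces T₀ ⊃ ⋯ ⊃ T_J, and (L,T_J) has the law of (L,T).

*Step 1: there is a₀ such that limsup 𝔼a(T₀,M) ≤ a₀ for every fixed M.*

In Model S, given (L,T₀), the vector P_{T₀}Γ has the same law as the initial pattern. We apply Proposition 4 with b = 1.

In Model M, choose κ > 0 so small that δ > D\_\* still holds with b = 1. We apply Proposition 4 with this κ and with κ = 0, subtract, and divide by κ.

In both models we obtain P_{T₀}Γ−Z−R ∈ L, where Z ∈ T₀^⊥ has norm bounded by a constant and ‖R‖ → 0 in probability. The remaining part of Γ lies in T₀^⊥ and w.h.p. has norm at most 3. So N_{T₀,M}(Γ) ≤ a₀ w.h.p., with a₀ independent of M. The variable N_{T₀,M}(Γ) is at most M‖Γ‖, so it is bounded in L². Step 1 follows.

*Step 2: thinning allows the penalty M to grow.*

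Put M_j = M₀^{(3/2)^j}. Choose the constant M₀ > 1 so large that

$$4^j\varepsilon^{-2}\big(1+C_0\Lambda M_{j-1}^{1/2}\big)\le M_{j-1}\qquad\text{for all }j\ge1 .$$

Condition on L and on the process through step j−1. Write M = M_{j−1}, and suppose a(T_{j−1},M) ≤ Λ. For fixed Γ, let (Z,R) attain N_{T_{j−1},M}(Γ). Let 𝒜 be the map from the j-th thinning. Modulo L,

$$\Gamma=(Z+\mathcal AR)+(R-\mathcal AR),\qquad Z+\mathcal AR\in T_j^\perp .$$

Since N_{T_j,M_j} ≤ M^{1/2}N_{T_{j−1},M}, we get

$$N_{T_j,M_j}(\Gamma)\le\|Z\|+\varepsilon_j^{-2}\|R\|+M^{1/2}N_{T_{j-1},M}(R-\mathcal AR).$$

By Lemma 10, the mean of the right side over the thinning is at most

$$\|Z\|+\varepsilon_j^{-2}\big(1+C_0\Lambda M^{1/2}\big)\|R\|\le\|Z\|+M\|R\|=N_{T_{j-1},M}(\Gamma).$$

Now average over Γ. It follows that a(T_j,M_j), stopped when it first exceeds Λ, is a nonnegative supermartingale. By the maximal inequality and Step 1,

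$$\mathbb P\big(a(T_J,M_J)>\Lambda\big)\le a_0/\Lambda+o(1).$$

*Step 3: a large enough penalty is exact.*

Suppose a(T_J,M_J) ≤ Λ. For each coordinate vector e of 𝓗, conditioning on the corresponding entry of Γ and using Jensen's inequality gives N_{T_J,M_J}(e) ≤ 2Λ√n. Summing over at most n² coordinates,

$$N_{T_J,M_J}(X)\le\Lambda'\|X\|\quad\text{for all }X,\qquad\text{where }\Lambda'=2\Lambda n^{5/2}.$$

The number M_J grows faster than any power of n, so M_J ≥ 2Λ′ for large n. Every X therefore equals Z+R modulo L, with Z ∈ T_J^⊥, ‖Z‖ ≤ Λ′‖X‖ and ‖R‖ ≤ ‖X‖/2.

Iterating on the residual gives N_{T_J}(X) ≤ 2Λ′‖X‖ ≤ M_J‖X‖. Hence L+T_J^⊥ = 𝓗 and N_{T_J} = N_{T_J,M_J}. In particular a(T_J) ≤ Λ. ∎

### 6.3 Proof of Theorem 1(1)

Let δ > δ\_\*(ρ). By continuity, choose ε₀ > 0 and b < 1 such that ρ+2ε₀ < 1 and δ > D\_\* for the parameters (ρ+2ε₀, b, κ = 0). Put ε = ⌈ε₀m⌉/m.

Let E be a random pattern of density p+2ε, and thin it once with parameter ε. The result E′ has the law of the pattern in the theorem, so it suffices to verify (1) for E′. The constant c = p/(p+2ε) of Lemma 10 is bounded away from zero.

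Fix η > 0. By Proposition 11, applied at density ρ+2ε₀, there is Λ such that with probability at least 1−η−o(1),

$$L+T^\perp=\mathcal H\quad\text{and}\quad a(T)\le\Lambda .$$

By Proposition 4, w.h.p. there is

$$Y=E+Z+R\in L,\qquad Z\in T^\perp,\quad\|Z\|\le b,\quad\|R\|=o(1).$$

Condition on (E,L) with these properties, and choose Z and R before thinning. Fix γ ∈ (0,1) with 2C₀Λγ/(1−b) ≤ η, and put

$$X=(R-\mathcal AR)-\gamma(E'-cE).$$

The first term will move the residual into T′^⊥. The second will create slack on the deleted part of the pattern.

By Lemma 10, 𝔼N_T(X) ≤ C₀Λγ+o(1). So with conditional probability at least 1−η−o(1), there is Z₁ ∈ T^⊥ with ‖Z₁‖ ≤ (1−b)/2 and X−Z₁ ∈ L. Then L contains

$$Y-X+Z_1=\big(1+\gamma(1-c)\big)E'+\Big[(1-\gamma c)(E-E')+Z+Z_1+\mathcal AR\Big].$$

By Lemma 10, the bracket lies in T′^⊥ and has norm at most

$$\max\Big(1-\gamma c,\ \frac{1+b}2\Big)+o(1)<1 .$$

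Dividing by 1+γ(1−c) ≥ 1 gives the certificate required in (1). Also L+T′^⊥ ⊃ L+T^⊥ = 𝓗.

So recovery is exact and unique with probability at least 1−2η−o(1). Since η is arbitrary, Theorem 1 is proved. ∎
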